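\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[left=2cm,right=2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Open Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\Div}{\operatorname{div}}
\allowdisplaybreaks

\title[Uniqueness for the $p$-Laplace system]{The sharp threshold for uniqueness in the $p$-Laplace system with integrable data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine when the Dirichlet problem for the system $-\Delta_pu=f$ in a bounded open subset of $\R^d$, $1<p<d$, has only one solution obtained as a limit of approximations. For a single equation this is known to be the case for all $f\in L^1$. For systems of two or more equations we prove that it is the case for all $f\in L^m$ if and only if $m\geq m_*$, where $m_*=m_*(p,d)$ is explicit and, for $p\neq2$, lies strictly between $1$ and the duality exponent. Uniqueness follows from a nonlinear Gagliardo--Nirenberg inequality and a vectorial Kato-type inequality. Below $m_*$ we construct a datum, smooth away from one point, which admits a continuum of solutions.
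\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Dirichlet problem for the $p$-Laplace system
\begin{equation}\label{pe}
\begin{cases}-\Delta_pu=f&\text{in }\Omega,\\ u=0&\text{on }\partial\Omega.\end{cases}
\end{equation}
Throughout, $\Omega\subset\R^d$ is a nonempty bounded open set, $d\geq2$, $1<p<d$, and $\Delta_pu=\Div(|\nabla u|^{p-2}\nabla u)$. The unknown $u$ and the datum $f\in L^m(\Omega)$, $m\geq1$, take values in $\R^N$.

Let us say at once what is meant by a solution; details are in Section~\ref{sec:prelim}. If $m$ is at least the duality exponent
\[
\overline m:=\frac{dp}{d(p-1)+p},
\]
then \eqref{pe} has exactly one weak solution in $W^{1,p}_0(\Omega)$. For $m<\overline m$ there may be no solution of finite energy, and the distributional formulation alone is too weak: for every $p\neq2$, Colombo and Tione \cite{CT} found very weak $p$-harmonic functions in the disc with affine boundary values and infinite energy. The standard remedy is to approximate $f$ in $L^1(\Omega)$ by bounded data and pass to the limit in the corresponding weak solutions. The limits are called \emph{approximable solutions}, or SOLA. The problem is well posed in this class only if the limit does not depend on the approximation.

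\smallskip
For $N=1$ this construction goes back to Boccardo and Gallou\"et \cite{BG1,BG2}. Uniqueness for all $f\in L^1(\Omega)$ was proved by Dall'Aglio \cite{Da} and, in the language of entropy solutions, by B\'enilan, Boccardo, Gallou\"et, Gariepy, Pierre, and V\'azquez \cite{B6}. For systems, existence is due to Fuchs and Reuling \cite{FR} and to Dolzmann, Hungerb\"uhler, and M\"uller \cite{DHM1}. Solutions obtained by approximation are the object of much of the regularity theory below the duality exponent, see for instance \cite{KM,CM,DKM}.

Much less is known about their uniqueness when $N\geq2$, because the scalar proof tests the equation with a truncation of the difference of two solutions, and for systems the resulting integrand has no sign. Dolzmann, Hungerb\"uhler, and M\"uller \cite{DHM2} proved uniqueness in the conformal case $p=d$. Greco, Iwaniec, and Sbordone \cite{GIS} obtained uniqueness in grand Sobolev spaces, which are contained in $W^{1,q}$ for all $q<p$. Slightly below the natural exponent one has a~priori estimates and existence \cite{IS,BS}, and uniqueness is known for a class of systems with quadratic energy growth \cite{BDS}. To our knowledge, for $N\geq2$, $p\neq2$, and $p<d$, it has remained open for each $m\in[1,\overline m)$ whether data in $L^m(\Omega)$ determine the approximable solution.

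\smallskip
We answer this question for all $m$. Put
\begin{equation}\label{eq:threshold}
\gamma_*:=\left(\frac{\sqrt{p-1}-1}{\sqrt{p-1}+1}\right)^2,\qquad
m_*:=\frac{d(p-1+\gamma_*)}{d(p-1)+p\gamma_*}.
\end{equation}
If $p=2$, then $m_*=1$. Otherwise $1<m_*<\overline m$. For example, $d=2$ and $p=5/4$ give $m_*=26/23$ and $\overline m=10/7$. The positive part of the answer is the following.

\begin{theorem}[uniqueness]\label{thm:unique}
Let $N\geq1$ and $f\in L^{m_*}(\Omega,\R^N)$. Then \eqref{pe} has exactly one approximable solution.
\end{theorem}

We prove Theorem~\ref{thm:unique} in Section~\ref{sec:unique}. The method is taken from the work of Ka{\l}amajska, Pe\v{s}a, and Rutkowski \cite{KPR} on the scalar equation $-Pu=fu^{-\gamma}$, with $P$ linear and in nondivergence form. They derive a~priori bounds from the nonlinear Gagliardo--Nirenberg inequality
\[
\int_\Omega|\nabla u|^2u^{\gamma-1}\leq C\int_\Omega|Pu|\,u^\gamma,
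\]
and they obtain uniqueness by proving a weighted integrability of the right-hand side and then applying a Kato-type inequality to the difference of two solutions. For \eqref{pe} these tools work as follows.
\begin{itemize}
\item The Gagliardo--Nirenberg inequality holds for the system with every $\gamma\in(0,1]$, see Lemma~\ref{lem:GN}. For $f\in L^{m_*}(\Omega)$ it shows that $f$ is integrable with the weight $|u|^{\gamma_*}$.
\item With $z=u-v$ and $F=|\nabla u|^{p-2}\nabla u-|\nabla v|^{p-2}\nabla v$, the Kato-type inequality formally reads
\[
\Div\big(|z|^{\gamma-1}F^Tz\big)\geq|z|^{\gamma-1}z\cdot\Div F .
\]
The classical case is $p=2$, $\gamma=0$. For systems we have it when $\gamma\geq\gamma_*$, see Lemma~\ref{lem:Kato}. The algebraic condition behind this restriction is the one found by Cialdea and Maz'ya \cite{CiM} for the $L^{1+\gamma}$-dissipativity of linear systems.
\end{itemize}

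Our main result says that this restriction is a true feature of \eqref{pe}.

\begin{theorem}[nonuniqueness]\label{thm:nonunique}
Let $N\geq2$, $p\neq2$, $1\leq m<m_*$, and $x_0\in\Omega$. There is $f\in L^m(\Omega,\R^N)$, compactly supported in $\Omega$ and smooth in $\Omega\setminus\{x_0\}$, for which \eqref{pe} has a continuum of approximable solutions. Each of them is the almost everywhere limit of weak solutions whose data belong to $C_c^\infty(\Omega,\R^N)$, converge to $f$ in $L^m(\Omega)$, and agree with $f$ outside balls shrinking to $x_0$.
\end{theorem}

In particular, the scalar $L^1$ uniqueness theorem fails for systems for every $p\in(1,d)\setminus\{2\}$. No additional condition can restore it, if that condition is satisfied by weak solutions and is preserved by such approximations. The proof occupies Section~\ref{sec:nonunique} and has three parts.
\begin{enumerate}[label=\textbf{\arabic*)}]
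\item The Kato-type inequality yields a weighted stability estimate (Lemma~\ref{lem:stab}). Because of it, we only need two maps whose $p$-Laplacians agree approximately.
\item We construct a singular solution $w$ of a degenerate linear system, whose growth is arbitrarily close to the slowest one permitted by the Kato-type inequality (Lemma~\ref{lem:linear}). This is in the spirit of the examples of Serrin \cite{Se} and De Giorgi \cite{DG}. Our coefficients, however, must come from linearizing $\Delta_p$ at a gradient, and so we build them from matrices of rank one, arranged as in an electrical network.
\item Using rapid oscillations of the kind introduced by Nash \cite{Na}, we find a map $u$ at which the linearization of $\Delta_p$ is close to this linear system (Lemma~\ref{lem:pair}). Then $u$ is one solution, and a second one is found near $u+w$.
\end{enumerate}

Section~\ref{sec:prelim} fixes the notation and definitions. The two theorems are proved in Sections~\ref{sec:unique} and~\ref{sec:nonunique}, and Section~\ref{sec:final} collects some consequences and questions.

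\section{Preliminaries}\label{sec:prelim}

\subsection{General notation}
The Euclidean scalar product and norm of vectors and of matrices are denoted by a dot and by $|\cdot|$. For $\zeta\in\R^N$ and $\eta\in\R^d$ we write $\zeta\otimes\eta=\zeta\eta^T\in\R^{N\times d}$. The divergence of a matrix field is taken row by row. The ball of radius $r$ centered at the origin is $B_r$. We often omit the target space from the symbols of function spaces.

We write $X\lesssim Y$, or $X=O(Y)$, if $|X|\leq CY$, and $X\approx Y$ if $X\lesssim Y\lesssim X$. The constant $C$ may depend on all fixed parameters, but not on the point $x$, on the index of a sequence, or on the truncation level $k$.

\subsection{Specific notation}
For $\xi,\xi'\in\R^{N\times d}$ let
\[
\A(\xi)=|\xi|^{p-2}\xi,\qquad D(\xi,\xi')=(\A(\xi)-\A(\xi'))\cdot(\xi-\xi').
\]
For $\xi\neq0$ the derivative of $\A$ is the symmetric operator
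\begin{equation}\label{eq:derivative}
\A'(\xi)X=|\xi|^{p-2}\Big(X+(p-2)\frac{\xi\cdot X}{|\xi|^2}\,\xi\Big).
\end{equation}
For $a,t\geq0$ put $h_a(t)=(a+t)^{p-2}t$, with $h_0(0)=0$. We use the standard estimates
\begin{equation}\label{eq:standard}
|\A(\xi+X)-\A(\xi)|\approx h_{|\xi|}(|X|),\qquad D(\xi+X,\xi)\approx|X|\,h_{|\xi|}(|X|),
\end{equation}
and the shifted Young inequality, see \cite{DE}: for every $c>0$ there is $C=C(c,p)$ such that
\begin{equation}\label{eq:young}
t\,h_a(s)+s\,h_a(t)\leq c\,t\,h_a(t)+C\,s\,h_a(s),\qquad a,s,t\geq0.
\end{equation}
To check \eqref{eq:young}, note that $h_a$ is increasing and
$\vartheta^{\max\{1,p-1\}}h_a(t)\leq h_a(\vartheta t)\leq\vartheta^{\min\{1,p-1\}}h_a(t)$ for $0<\vartheta\leq1$. Then fix a small $\vartheta$ and distinguish the cases $s\leq\vartheta t$ and $s>\vartheta t$.

We also set $q(\gamma)=d(p-1+\gamma)/(d-p)$. The numbers in \eqref{eq:threshold} satisfy
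\begin{equation}\label{eq:identities}
\frac{1-\gamma_*}{1+\gamma_*}=\frac{2\sqrt{p-1}}{p},\qquad \frac1{m_*}+\frac{\gamma_*}{q(\gamma_*)}=1.
\end{equation}

\subsection{Notions of solution}

\begin{definition}[weak solution]
For $f\in L^\infty(\Omega,\R^N)$ we denote by $Sf$ the unique $u\in W^{1,p}_0(\Omega,\R^N)$ such that
\[
\int_\Omega\A(\nabla u)\cdot\nabla\varphi=\int_\Omega f\cdot\varphi,\qquad\varphi\in W^{1,p}_0(\Omega,\R^N).
\]
\end{definition}

The map $Sf$ is the minimizer of a strictly convex coercive functional, and \eqref{eq:standard} implies that $S\colon L^\infty(\Omega)\to W^{1,p}_0(\Omega)$ is continuous.

\begin{definition}[approximable solution]
Let $f\in L^1(\Omega,\R^N)$. A measurable map $u\colon\Omega\to\R^N$ is an approximable solution to \eqref{pe} if there are $f_n\in L^\infty(\Omega,\R^N)$ such that $f_n\to f$ in $L^1(\Omega)$ and $Sf_n\to u$ almost everywhere.
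\end{definition}

Lemma~\ref{lem:compact} below attaches a gradient to every approximable solution and shows that the system holds in the sense of distributions.

\section{Proof of Theorem \ref{thm:unique}. The uniqueness result}\label{sec:unique}

\subsection{Three auxiliary lemmas}

The first lemma is a truncated, vectorial form of the inequality used in \cite{KPR}. For scalar equations, estimates of this type appear in \cite{BG2}.

\begin{lemma}[nonlinear Gagliardo--Nirenberg inequality]\label{lem:GN}
Let $f\in L^\infty(\Omega)$, $u=Sf$, $0<\gamma\leq1$, and $k>0$. Then
\begin{equation}\label{eq:GN}
\big\|\min\{|u|,k\}\big\|_{L^{q(\gamma)}(\Omega)}^{p-1+\gamma}\lesssim\int_{\{0<|u|\leq k\}}|\nabla u|^p|u|^{\gamma-1}\leq\frac1\gamma\int_\Omega|f|\min\{|u|,k\}^\gamma,
\end{equation}
with a constant depending only on $d$ and $p$. In particular,
\begin{equation}\label{eq:energy}
\int_{\{|u|\leq k\}}|\nabla u|^p\leq\int_\Omega|f|\min\{|u|,k\}.
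\end{equation}
\end{lemma}

\begin{proof}
For $0<\epsilon<k$ let $\Psi(t)=\min\{\epsilon^{\gamma-1}t,t^\gamma,k^\gamma\}$. The map $\varphi=\Psi(|u|)u/|u|$ is a Lipschitz function of $u$ and belongs to $W^{1,p}_0(\Omega)$. Almost everywhere in $\{u\neq0\}$ we have
\[
\nabla u\cdot\nabla\varphi=\Psi'(|u|)\,\big|\nabla|u|\big|^2+\frac{\Psi(|u|)}{|u|}\Big(|\nabla u|^2-\big|\nabla|u|\big|^2\Big),
\]
where the first term is read as zero when $|u|$ is a corner point of $\Psi$. This expression is nonnegative, and it is at least $\gamma|u|^{\gamma-1}|\nabla u|^2$ in $\{\epsilon<|u|\leq k\}$. Testing with $\varphi$ and letting $\epsilon\to0$ gives the second inequality in \eqref{eq:GN}. The first follows from the Sobolev inequality for $(\min\{|u|,k\}^{(p-1+\gamma)/p}-\epsilon)_+$ as $\epsilon\to0$. Finally, \eqref{eq:energy} is the case $\gamma=1$, since $\nabla u=0$ almost everywhere in $\{u=0\}$.
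\end{proof}

The next lemma is known, see \cite{DHM1}. We include a short proof, which uses a device of Dal Maso and Murat \cite{DM}. Fix $\eta\in C_c^\infty(\R^N)$ with $0\leq\eta\leq1$, $\eta(y)=1$ for $|y|\leq1$, and $\eta(y)=0$ for $|y|\geq2$.

\begin{lemma}[compactness]\label{lem:compact}
Let $f_n\in L^\infty(\Omega)$ converge to $f$ in $L^1(\Omega)$, and let $u_n=Sf_n$. Along a subsequence, $u_n$ and $\nabla u_n$ converge almost everywhere to finite limits, denoted by $u$ and $\nabla u$. In $\{|u|<k\}$ the field $\nabla u$ agrees with the weak gradient of $\eta(u/k)u\in W_0^{1,p}(\Omega)$. Moreover, $\A(\nabla u)\in L^1(\Omega)$ and $-\Div\A(\nabla u)=f$ in the sense of distributions.
\end{lemma}

Thus $\nabla u$ is determined by $u$, and it is the classical gradient in any open set where $u$ is smooth.

\begin{proof}
By \eqref{eq:GN} with $\gamma=1$ we have $|\{|u_n|>k\}|\lesssim k^{-d(p-1)/(d-p)}$. Combining this with \eqref{eq:energy} for $k=t^{(d-p)/(d-1)}$, we get
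\begin{equation}\label{eq:tail}
|\{|\nabla u_n|>t\}|\lesssim t^{-d(p-1)/(d-1)}.
\end{equation}
For each $k$ the maps $\eta(u_n/k)u_n$ are bounded in $W_0^{1,p}(\Omega)$. By the Rellich theorem and a diagonal argument, a subsequence of $(u_n)$ converges in measure and almost everywhere to some finite $u$.

Let $z=u_i-u_n$ for two members of this subsequence, and let $0<\epsilon\leq1\leq k$. Test the difference of their equations with $\eta(u_i/k)\eta(z/\epsilon)z$. Let $g$ be equal to $(|\nabla u_i|+|\nabla u_n|)^p$ where $|u_i|,|u_n|\leq2k+2$, and to zero elsewhere. By \eqref{eq:energy} we have $\int_\Omega g\leq C_k$, and therefore
\[
\int_{\{|u_i|\leq k,\ |z|\leq\epsilon\}}D(\nabla u_i,\nabla u_n)\leq C_k\epsilon+C\int_{\{\epsilon<|z|\leq2\epsilon\}}g.
\]
Given $L\in\mathbb N$, the last integral is at most $C_k/L$ for one of the values $\epsilon=2^{-L-1},\dots,2^{-2L}$. Hence
\[
\int_{\{|u_i|\leq k,\ |z|\leq4^{-L}\}}D(\nabla u_i,\nabla u_n)\leq\frac{C_k}L .
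\]
Choosing first $k$ and then $L$ large, we see that $D(\nabla u_i,\nabla u_n)\to0$ in measure as $i,n\to\infty$. By \eqref{eq:standard} and \eqref{eq:tail}, $(\nabla u_n)$ is a Cauchy sequence in measure, so a further subsequence converges almost everywhere. Its limit is identified by the weak convergence of $\eta(u_n/k)u_n$ in $W^{1,p}_0(\Omega)$. Finally, \eqref{eq:tail} and the Vitali theorem give $\A(\nabla u_n)\to\A(\nabla u)$ in $L^1(\Omega)$.
\end{proof}

\begin{lemma}[a Kato-type inequality for systems]\label{lem:Kato}
Let $\gamma_*\leq\gamma\leq1$ and $c_\gamma=(\gamma-\gamma_*)/(1-\gamma_*)$. Let $u,v\in W^{1,p}_0(\Omega,\R^N)$, and let $\Phi$ be a Lipschitz function with $\inf_\Omega\Phi>0$. Put
\[
z=u-v,\qquad Z=\max\{|z|,\Phi\},\qquad F=\A(\nabla u)-\A(\nabla v).
\]
Then $\psi=Z^{\gamma-1}z$ belongs to $W^{1,p}_0(\Omega)$. Almost everywhere, $|\nabla\psi|\leq Z^{\gamma-1}(|\nabla z|+|\nabla\Phi|)$ and
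\begin{equation}\label{eq:Kato}
F\cdot\nabla\psi\geq
\begin{cases}
c_\gamma Z^{\gamma-1}D(\nabla u,\nabla v)&\text{in }\{|z|>\Phi\},\\
Z^{\gamma-1}\big(D(\nabla u,\nabla v)-|F||\nabla\Phi|\big)&\text{in }\{|z|\leq\Phi\}.
\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
The map $\psi$ is a Lipschitz function of $(z,\Phi)$ which vanishes for $z=0$, and
\[
\nabla\psi=Z^{\gamma-1}\Big(X-(1-\gamma)\frac zZ\otimes\nabla Z\Big),\qquad X:=\nabla z.
\]
In $\{|z|\leq\Phi\}$ we have $\nabla Z=\nabla\Phi$ almost everywhere, and both claims follow. In $\{|z|>\Phi\}$ we have $Z^{-1}z\otimes\nabla Z=\Pi X$, where $\Pi=zz^T/|z|^2$ is an orthogonal projection. This gives the bound for $|\nabla\psi|$. It remains to prove that
\begin{equation}\label{eq:algebra}
F\cdot(X-(1-\gamma)\Pi X)\geq c_\gamma\,F\cdot X.
\end{equation}
Both sides are affine in $\gamma$ and they agree for $\gamma=1$. So we may assume that $\gamma=\gamma_*$ and $X\neq0$.

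We have $F=\mathbb BX$ with $\mathbb B=\int_0^1\A'(\nabla v+tX)\,dt$. By \eqref{eq:derivative}, $\mathbb B$ is symmetric and its eigenvalues lie between $b$ and $(p-1)b$, where $b=\int_0^1|\nabla v+tX|^{p-2}dt\in(0,\infty)$. Thus $(F-bX)\cdot(F-(p-1)bX)\leq0$, which gives the Kantorovich inequality
\[
pb\,F\cdot X\geq|F|^2+(p-1)b^2|X|^2\geq2b\sqrt{p-1}\,|F||X|.
\]
Since $|X-2\Pi X|=|X|$, we conclude from \eqref{eq:identities} that
\[
F\cdot(X-(1-\gamma_*)\Pi X)=\frac{1+\gamma_*}2F\cdot X+\frac{1-\gamma_*}2F\cdot(X-2\Pi X)\geq0.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:unique}}
Existence follows from Lemma~\ref{lem:compact}. Let $u$ and $v$ be approximable solutions, obtained from $u_n=Sf_n$ and $v_n=Sg_n$. We may assume that the gradients also converge almost everywhere. In this subsection $\gamma=\gamma_*<1$.

\subsubsection{Weighted integrability of $f$}
We claim that
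\begin{equation}\label{eq:weighted}
\int_\Omega|f|\,(|u|^\gamma+|v|^\gamma)<\infty.
\end{equation}
If $p=2$, then $\gamma=0$ and there is nothing to prove. Otherwise we apply \eqref{eq:GN} to $u_n$ and let $n\to\infty$ with $k$ fixed. The H\"older inequality and \eqref{eq:identities} give
\[
\big\|\min\{|u|,k\}\big\|_{L^{q(\gamma)}}^{p-1+\gamma}\lesssim\int_\Omega|f|\min\{|u|,k\}^\gamma\leq\|f\|_{L^{m_*}}\big\|\min\{|u|,k\}\big\|_{L^{q(\gamma)}}^{\gamma}.
\]
Letting $k\to\infty$ we get $u\in L^{q(\gamma)}(\Omega)$. The same holds for $v$, and \eqref{eq:weighted} follows.

\subsubsection{Equality of the gradients}
Let $1\leq L\leq k$, $z_n=u_n-v_n$, and
\[
H_n=\min\Big\{1,\Big(2-\frac{|u_n|+|v_n|}k\Big)_+\Big\},\qquad E_n=\{|u_n|+|v_n|\leq2k\}.
\]
Let $\psi_n$ be given by Lemma~\ref{lem:Kato} for $u_n$, $v_n$, and $\Phi\equiv L$. In $E_n$ we have $|\psi_n|\leq(2k)^\gamma$. Testing the difference of the equations with $H_n\psi_n$ and using \eqref{eq:Kato}, we obtain
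\[
L^{\gamma-1}\int_{\{|z_n|\leq L\}}H_nD(\nabla u_n,\nabla v_n)\lesssim k^\gamma\|f_n-g_n\|_{L^1}+k^{\gamma-1}\int_{E_n}\big(|\nabla u_n|^p+|\nabla v_n|^p\big).
\]
We estimate the last integral by \eqref{eq:energy} and let $n\to\infty$. By the Fatou lemma,
\[
L^{\gamma-1}\int_{\{|u-v|<L,\ |u|+|v|<k\}}D(\nabla u,\nabla v)\lesssim\int_\Omega|f|\,k^{\gamma-1}\big(\min\{|u|,2k\}+\min\{|v|,2k\}\big).
\]
The integrand on the right tends to zero as $k\to\infty$ and is at most $2|f|(|u|^\gamma+|v|^\gamma)$. By \eqref{eq:weighted}, the integral tends to zero. As $L$ is arbitrary, $\nabla u=\nabla v$ almost everywhere.

\subsubsection{Equality of the solutions}
The Poincar\'e inequality and \eqref{eq:energy} give
\[
\int_\Omega H_n\min\{|z_n|,1\}\lesssim\int_{E_n}|\nabla z_n|+\int_\Omega|\nabla H_n|\lesssim\int_{E_n}|\nabla z_n|+k^{\frac1p-1}.
\]
For fixed $k$, the functions $\mathbf 1_{E_n}|\nabla z_n|$ are bounded in $L^p(\Omega)$ and tend to zero almost everywhere, hence in $L^1(\Omega)$. Letting $n\to\infty$ and then $k\to\infty$, we find that $u=v$. \qed

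\section{Proof of Theorem \ref{thm:nonunique}. The nonuniqueness result}\label{sec:nonunique}

In this section $p\neq2$, so that $0<\gamma_*<1$. We may assume that $x_0=0$. We may also assume that $N=2$, because zero components can be appended to the data and to the solutions. We identify the target $\R^2$ with $\C$, the dot still being the real scalar product. For $x\neq0$ we write $r=|x|$ and $\hat x=x/r$. We fix a smooth radial function $\chi\colon\R^d\to[0,1]$ which vanishes in $B_1$ and equals $1$ outside $B_2$, and we put $r_n=2^{-n}$.

\subsection{A stability estimate}

\begin{lemma}[weighted stability]\label{lem:stab}
Let $\gamma_*<\gamma<1$. Suppose that $y,v\in W^{1,p}_0(\Omega)$ and $R\in L^{p/(p-1)}(\Omega)$ satisfy
\[
\Div\big(\A(\nabla y)-\A(\nabla v)+R\big)=0\quad\text{in }\Omega.
\]
Let $\Phi$ be Lipschitz with $\inf_\Omega\Phi>0$, and let $\Theta\geq0$ be a measurable function such that
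\begin{equation}\label{eq:Theta}
|R|\leq h_{|\nabla v|}(\Theta),\qquad|\nabla\Phi|\leq\Theta .
\end{equation}
Then
\[
\int_\Omega D(\nabla y,\nabla v)\max\{|y-v|,\Phi\}^{\gamma-1}\leq C(p,\gamma)\int_\Omega\Theta\,h_{|\nabla v|}(\Theta)\,\Phi^{\gamma-1}.
\]
\end{lemma}

\begin{proof}
We use Lemma~\ref{lem:Kato} for the pair $y,v$, test the equation with $\psi$, and write $h=h_{|\nabla v|}$. By \eqref{eq:Kato}, \eqref{eq:standard}, and \eqref{eq:Theta},
\begin{align*}
c_\gamma\int_\Omega Z^{\gamma-1}D(\nabla y,\nabla v)&\leq\int_\Omega Z^{\gamma-1}\big(|F|\Theta+|R|(|\nabla z|+\Theta)\big)\\
&\lesssim\int_\Omega Z^{\gamma-1}\big(\Theta h(|\nabla z|)+|\nabla z|h(\Theta)+\Theta h(\Theta)\big).
\end{align*}
The left-hand side is finite and $c_\gamma>0$. We apply \eqref{eq:young} with a small $c$, absorb the term $|\nabla z|h(|\nabla z|)\approx D(\nabla y,\nabla v)$, and use $Z^{\gamma-1}\leq\Phi^{\gamma-1}$.
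\end{proof}

\subsection{A singular solution of a linear system}

We say that a smooth map $g$ on $\R^d\setminus\{0\}$ has \emph{order} $\sigma$ if $|\nabla^kg|\leq C_kr^{\sigma-k}$ for all $k\geq0$. In the next lemma one may think of $w$ as a voltage and of $J$ as a current, each with two components. Space is divided into perfect conductors, where $\nabla w=0$, insulators, where $J=0$, and resistors, where $J$ is a positive multiple of $\M\nabla w$.

\begin{lemma}[the network]\label{lem:linear}
Let $0<\gamma_0<\gamma_*$ and $\beta>0$. On $\R^d\setminus\{0\}$ there exist a $\C$-valued map $w$ of order $-\beta$, an $\R^{2\times d}$-valued field $J$ of order $1-d+\gamma_0\beta$, and a $\C$-valued map $\tau$ of order $0$ with $|\tau|=1$, such that the following holds with $\M=\A'(\tau\otimes\hat x)$.
\begin{enumerate}[label=\textup{\textbf{(\alph*)}}]
\item $\Div J=0$.
\item At each point where $\nabla w\neq0$ and $J\neq0$, the matrix $J$ is a positive multiple of $\M\nabla w$.
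\item There is a set $E$ such that $\int_{E\cap B_\rho}r^{-d}dx=\infty$ for all $\rho>0$, and in $E$ we have $|\nabla w|\approx r^{-\beta-1}$ and $|J|\approx r^{1-d+\gamma_0\beta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1. The resistors.} Let $\theta_*=2\arctan\sqrt{\gamma_*}$. By \eqref{eq:identities}, $\cos\theta_*=2\sqrt{p-1}/p$. For a unit vector $\tau\in\C$ put
\[
M_\tau\zeta=\zeta+(p-2)(\tau\cdot\zeta)\tau .
\]
The map $M_1$ sends $1\pm i\sqrt{p-1}$ to $p-1\pm i\sqrt{p-1}$. It therefore turns these two vectors by the angle $\theta_*$, in opposite senses. For fixed $\zeta\neq0$, the oriented angle from $\zeta$ to $M_\tau\zeta$ lies in $(-\pi/2,\pi/2)$ and is continuous in $\tau$. By rotation invariance it takes the values $\pm\theta_*$, and hence all values in between.

For a positive integer $K$ let $\phi=\pi/K$, $a=\phi/\sqrt{\gamma_0}$, and
\[
\zeta_\pm=e^{a\pm i\phi}-1,\qquad\zeta'_\pm=\mp i\big(e^{\pm i\phi}-e^{-\gamma_0a}\big).
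\]
As $K\to\infty$, we have $\zeta_\pm/a\to1\pm i\sqrt{\gamma_0}$ and $\zeta'_\pm/\phi\to1\mp i\sqrt{\gamma_0}$. So the angle between $\zeta_\pm$ and $\zeta'_\pm$ tends to $2\arctan\sqrt{\gamma_0}<\theta_*$. We fix $K$ large and choose unit vectors $\tau_\pm$ such that
\begin{equation}\label{eq:Ohm}
\zeta'_\pm\text{ is a positive multiple of }M_{\tau_\pm}\zeta_\pm .
\end{equation}

\emph{Step 2. A planar pattern.} Let $\alpha\in C^\infty(\R)$ be even, nonincreasing on $[0,\infty)$, equal to $1$ on $[0,\frac13]$ and to $0$ on $[\frac23,\infty)$. We also require that $\alpha(t)+\alpha(1-t)=1$ on $[0,1]$ and $\alpha'(\frac12)<0$. For $(s,t)\in\R^2$, summing over integers $j,l$, define
\begin{align*}
W(s,t)&=\sum_{j+l\text{ even}}e^{aj+il\phi}\,\alpha(s-j)\,\alpha\Big(\frac{t-l}2\Big),\\
\Xi(s,t)&=-i\sum_{j+l\text{ odd}}e^{-\gamma_0aj+il\phi}\,\alpha\Big(\frac{s-j}2\Big)\,\alpha(t-l).
\end{align*}
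Both functions are smooth and $2K$-periodic in $t$. The function $W$ and its derivatives are $O(e^{as})$, while $\Xi$ and its derivatives are $O(e^{-\gamma_0as})$.

If $j+l$ is even, then $W$ is constant on the rectangle $\{|s-j|\leq\frac13,\ |t-l|\leq\frac23\}$. If $j+l$ is odd, then $\Xi$ is constant on the rectangle $\{|s-j|\leq\frac23,\ |t-l|\leq\frac13\}$. These rectangles cover all points having a coordinate within $\frac13$ of an integer. The rest of the plane consists of the squares
\[
Q_{jl}^\pm=\big\{\tfrac13<s-j<\tfrac23,\ \ \tfrac13<\pm(t-l)<\tfrac23\big\},\qquad j+l\text{ even}.
\]
In $Q_{jl}^\pm$ each sum has two nonzero terms at most, and
\begin{align*}
W&=e^{aj+il\phi}\big[\alpha(s-j)+e^{a\pm i\phi}(1-\alpha(s-j))\big],\\
\Xi&=-ie^{-\gamma_0aj+il\phi}\big[e^{-\gamma_0a}\alpha(t-l)+e^{\pm i\phi}(1-\alpha(t-l))\big].
\end{align*}
Thus in this square $\partial_tW=\partial_s\Xi=0$ and
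\begin{equation}\label{eq:square}
\partial_sW=|\alpha'(s-j)|\,e^{aj}\,e^{il\phi}\zeta_\pm,\qquad\partial_t\Xi=|\alpha'(t-l)|\,e^{-\gamma_0aj}\,e^{il\phi}\zeta'_\pm .
\end{equation}
For $Q=Q_{jl}^\pm$, with center $(s_Q,t_Q)$, let $T_Q\in[0,2\pi)$ be the argument of $e^{il\phi}\tau_\pm$. The function
\[
T(s,t)=\sum_QT_Q\,\alpha(s-s_Q)\,\alpha(t-t_Q)
\]
is $2K$-periodic in $t$, is bounded together with each derivative, and equals $T_Q$ in $Q$.

\emph{Step 3. Transfer to $\R^d$.} Write $x_1+ix_2=r\varrho e^{i\theta}$ with $\varrho\in[0,1]$, and where $\varrho>0$ put
\[
s=-\frac\beta a\log r,\qquad t=\frac\theta\phi .
\]
Choose smooth functions $\kappa_0,\kappa_1\colon[0,1]\to[0,1]$ which vanish near $0$ and equal $1$ near $1$, with $\kappa_0=1$ in a neighborhood of the support of $\kappa_1$. (If $d=2$, then $\varrho\equiv1$ and they play no role.) With the vector fields $Y_1=-\frac a\beta x$ and $Y_2=\phi\,(-x_2,x_1,0,\dots,0)$, we define
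\[
w=\kappa_0(\varrho)W,\qquad J=\kappa_1(\varrho)\,r^{-d}\big(\partial_t\Xi\otimes Y_1-\partial_s\Xi\otimes Y_2\big),\qquad\tau=e^{i\kappa_0(\varrho)T}.
\]
By periodicity these maps are well defined. They have the stated orders because $e^{as}=r^{-\beta}$.

On functions of $(s,t,\varrho)$, the fields $Y_1$ and $Y_2$ act as $\partial_s$ and $\partial_t$. Moreover, $\Div(r^{-d}Y_1)=\Div(r^{-d}Y_2)=0$. Hence $\Div J=\kappa_1r^{-d}(\partial_s\partial_t\Xi-\partial_t\partial_s\Xi)=0$, which is (a).

If $\nabla w\neq0$ and $J\neq0$ at some point, then $\kappa_0=1$ near this point and $(s,t)$ lies in a square $Q_{jl}^\pm$. There $\tau=e^{il\phi}\tau_\pm$ and
\[
\M\nabla w=-\frac\beta{ar}\,(M_\tau\partial_sW)\otimes\hat x,\qquad J=-\frac a\beta\,\kappa_1r^{1-d}\,\partial_t\Xi\otimes\hat x .
\]
So (b) follows from \eqref{eq:Ohm} and \eqref{eq:square}.

Finally, let $E$ be the set where $\kappa_1(\varrho)=1$ and $(s,t)$ is within a small fixed distance of the center of $Q^+_{j0}$ for some even $j$. This set has interior points and is invariant under the dilation by $e^{-2a/\beta}$. Together with \eqref{eq:square}, this gives (c).
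\end{proof}

\subsection{Two maps with almost the same $p$-Laplacian}

\begin{lemma}[the approximate pair]\label{lem:pair}
Let $1\leq m<m_*$. There exist numbers $\gamma\in(\gamma_*,1)$, $\lambda\in(0,d/m)$, and $b>0$, smooth maps $u,v\colon\R^d\setminus\{0\}\to\C$ vanishing outside a compact subset of $\Omega$, and a smooth field $R\colon\R^d\setminus\{0\}\to\R^{2\times d}$, such that the following holds with $\Phi=r^{-b}$.
\begin{enumerate}[label=\textup{\textbf{(\alph*)}}]
\item In $\Omega\setminus\{0\}$ the fields $\A(\nabla u)$ and $\A(\nabla v)$ are smooth, $\Div R=\Delta_pv-\Delta_pu$, and
\[
|\Delta_pu|+|\Delta_pv|+r^{-1}|R|\lesssim r^{-\lambda}.
\]
\item Some function $\Theta$ satisfies \eqref{eq:Theta} in $\Omega\setminus\{0\}$ and $\int_\Omega\Theta\,h_{|\nabla v|}(\Theta)\,\Phi^{\gamma-1}<\infty$.
\item $\int_\Omega D(\nabla u,\nabla v)\max\{|u-v|,\Phi\}^{\gamma-1}=\infty$.
\item For large $n$ there are $u_n,v_n\in C_c^\infty(\Omega)$, equal to $u,v$ outside $B_{4r_n}$, such that $\A(\nabla u_n)$ and $\A(\nabla v_n)$ are smooth and $|\Delta_pu_n|+|\Delta_pv_n|\lesssim r_n^{-\lambda}$ in $B_{4r_n}$.
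\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1. The parameters.} For $\nu>0$ and $\gamma_0>0$ define
\[
\beta=\frac{d-p-(p-2)\nu}{p-1+\gamma_0},\qquad\lambda=(p-1)(\beta+1)+1+3p\nu,\qquad\delta=\frac\nu4\Big(2+\frac1{|p-2|}\Big)^{-1}.
\]
For $\nu=0$ and $\gamma_0=\gamma_*$ these formulas give $\beta>0$ and $\lambda=d/m_*<d/m$. We first fix $\nu>0$ so small that $\beta>\nu$ and $\lambda<d/m$ when $\gamma_0=\gamma_*$. This fixes $\delta$. We then take $0<\gamma_0<\gamma_*<\gamma<1$ so close to $\gamma_*$ that these two inequalities persist and
\begin{equation}\label{eq:gap}
(\gamma-\gamma_0)\beta<\gamma\delta .
\end{equation}
We set $b=\beta-\delta>0$. The definition of $\beta$ is equivalent to
\begin{equation}\label{eq:balance}
(p-2)(\beta+1+\nu)=d-2-(1+\gamma_0)\beta .
\end{equation}
Let $w,J,\tau,\M,E$ be given by Lemma~\ref{lem:linear} for these $\gamma_0$ and $\beta$. In Steps 2--4 we work in a small punctured ball around the origin, and we write
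\[
\epsilon=\epsilon(x)=r^\delta,\qquad\text{so that}\quad\Phi=\epsilon\,r^{-\beta}.
\]

\emph{Step 2. A finite conductivity.} The fields $X_0=r^{\beta+1}\M\nabla w$ and $J_0=r^{d-1-\gamma_0\beta}J$ have order $0$, and $|X_0|\approx r^{\beta+1}|\nabla w|$. Put
\[
A=|X_0|,\quad B=|J_0|,\quad A_\epsilon=\sqrt{A^2+\epsilon^2},\quad B_\epsilon=\sqrt{B^2+\epsilon^2},\quad\omega=\frac{B_\epsilon}{A_\epsilon}.
\]
The function $\omega$ is smooth, and
\begin{equation}\label{eq:omega}
\epsilon\lesssim\omega\lesssim\epsilon^{-1},\qquad\omega A^2\lesssim1,\qquad|\nabla^k\log\omega|\lesssim(r\epsilon)^{-k}\quad(k=1,2).
\end{equation}
By Lemma~\ref{lem:linear}(b) we have $|\omega X_0-J_0|=|\omega A-B|$. Furthermore,
\[
|AB_\epsilon-BA_\epsilon|=|A(B_\epsilon-B)-B(A_\epsilon-A)|\leq\epsilon\max\{A,B\}\leq A_\epsilon B_\epsilon .
\]
Consequently,
\begin{equation}\label{eq:mismatch}
\frac{|\omega X_0-J_0|^2}\omega=\frac{(AB_\epsilon-BA_\epsilon)^2}{A_\epsilon B_\epsilon}\leq\epsilon\max\{A,B\}\lesssim\epsilon .
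\end{equation}
The intended size of $\nabla u$ is
\[
G=r^{-\beta-1-\nu}\omega^{1/(p-2)}.
\]
By \eqref{eq:balance}, \eqref{eq:omega}, and the identity $\epsilon^{2+1/|p-2|}=r^{\nu/4}$, we have
\begin{equation}\label{eq:G}
G^{p-2}=r^{2-d+(1+\gamma_0)\beta}\,\omega,\qquad r^{-\beta-1-3\nu/4}\lesssim G\lesssim\epsilon^2r^{-\beta-1-5\nu/4}.
\end{equation}

\emph{Step 3. The map $u$ near the origin.} For $\sigma\in\R$ and $0<\epsilon\leq1$ let
\[
\Gamma(\sigma,\epsilon)=\int_0^\sigma\frac{\cos t+i\epsilon\sin t}{|\cos t+i\epsilon\sin t|}\,dt .
\]
The integrand changes sign when $t$ is shifted by $\pi$, so $\Gamma$ is $2\pi$-periodic in $\sigma$. It describes a thin closed curve run with unit speed. The denominator is at least $\max\{|\cos t|,\epsilon\}$. Hence the derivatives of $\Gamma$ of order $k\leq2$ in $(\sigma,\epsilon)$ are $O(\epsilon^{-k})$, and
\begin{equation}\label{eq:thin}
\operatorname{dist}\big(\partial_\sigma\Gamma,\{-1,1\}\big)\lesssim\frac\epsilon{\epsilon+|\cos\sigma|}.
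\end{equation}
From now on $\Gamma$ and $\partial_\sigma\Gamma$ are evaluated at $(r^{-\nu},r^\delta)$, and $\mu=\mu(x)$ denotes the right-hand side of \eqref{eq:thin} at this point. Using complex multiplication, we define
\[
u=\frac1\nu\,r^{1+\nu}G\,\tau\,\Gamma .
\]
The main part of $\nabla u$ comes from differentiating the phase $r^{-\nu}$. Indeed, \eqref{eq:omega} gives
\[
r^{-1}|u|+\big|\nabla u+G\,(\tau\,\partial_\sigma\Gamma)\otimes\hat x\big|\lesssim G\,r^\nu\epsilon^{-1},\qquad|\nabla^2u|\lesssim G\,r^{-1-\nu}\epsilon^{-2}.
\]
Let $U=u+\vartheta w$ with $0\leq\vartheta\leq1$. Since $w$ has order $-\beta$ and $\delta<\nu/2$, we deduce from \eqref{eq:G} that
\begin{equation}\label{eq:mainpart}
r^{-1}|U|+\big|\nabla U+G\,(\tau\,\partial_\sigma\Gamma)\otimes\hat x\big|\lesssim r^{-\beta-1-\nu/4}\lesssim\epsilon G .
\end{equation}
In particular $|\nabla U|=G(1+O(\epsilon))$, and
\begin{equation}\label{eq:crude}
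r^{-\beta-1}\lesssim|\nabla U|,\qquad|\nabla U|+r|\nabla^2U|\lesssim r^{-\beta-1-3\nu}.
\end{equation}
It follows that
\begin{equation}\label{eq:fbound}
|\Delta_pU|\lesssim|\nabla U|^{p-2}|\nabla^2U|\lesssim r^{-\lambda}.
\end{equation}

\emph{Step 4. The residual.} Near the origin let
\begin{equation}\label{eq:R}
v=u+w,\qquad R=\A(\nabla v)-\A(\nabla u)-J.
\end{equation}
The map $\A'$ is even, homogeneous of degree $p-2$, and Lipschitz on $\{\frac12\leq|\xi|\leq2\}$. Since $\epsilon\leq2\mu$, the estimates \eqref{eq:thin} and \eqref{eq:mainpart} show that
\[
\A'(\nabla u+\vartheta\nabla w)=G^{p-2}\big(\M+O(\mu)\big),\qquad0\leq\vartheta\leq1 .
\]
We apply this to $\nabla w$ and integrate in $\vartheta$. By \eqref{eq:G}, \eqref{eq:mismatch}, and \eqref{eq:omega},
\[
|R|\lesssim r^{1-d+\gamma_0\beta}\big(|\omega X_0-J_0|+\mu\,\omega A\big)\lesssim r^{1-d+\gamma_0\beta}\,\omega^{1/2}\,(\epsilon^{1/2}+\mu).
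\]
We also have $|\nabla\Phi|\lesssim\epsilon r^{-\beta-1}\lesssim r^{-\beta-1}\omega^{-1/2}\epsilon^{1/2}$. Hence, for a large constant $C_0$, the function
\[
\Theta=C_0\,r^{-\beta-1}\,\omega^{-1/2}\,(\epsilon^{1/2}+\mu)
\]
satisfies $|R|\leq\frac12G^{p-2}\Theta$ and $|\nabla\Phi|\leq\Theta$. Moreover, $\Theta/G\lesssim r^{3\nu/4}\epsilon^{-1/2}\to0$ as $r\to0$, and so
\[
h_{|\nabla v|}(\Theta)=G^{p-2}\Theta\,(1+o(1)).
\]
Thus \eqref{eq:Theta} holds near the origin. There we also have $|R|\lesssim G^{p-1}\lesssim r^{1-\lambda}$ and
\[
\Theta\,h_{|\nabla v|}(\Theta)\,\Phi^{\gamma-1}\lesssim r^{-d-(\gamma-\gamma_0)\beta}\,\epsilon^{\gamma-1}(\epsilon+\mu^2).
\]

The mean value of $\mu^2$ over the shell $\{r_n<r<2r_n\}$ is $O(r_n^\delta)$. To see this, note that $\epsilon\approx r_n^\delta$ in the shell, and substitute $\sigma=r^{-\nu}$. The Jacobian is comparable to a constant in the shell, the variable $\sigma$ runs over an interval of length at least $\pi$ when $n$ is large, and $\int_0^\pi\epsilon^2(\epsilon+|\cos\sigma|)^{-2}d\sigma\lesssim\epsilon$ for constant $\epsilon$. Summing over the shells and using \eqref{eq:gap}, we get for small $\rho$
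\begin{equation}\label{eq:finite}
\int_{B_\rho}\Theta\,h_{|\nabla v|}(\Theta)\,\Phi^{\gamma-1}\lesssim\sum_{n\geq1}r_n^{\gamma\delta-(\gamma-\gamma_0)\beta}<\infty .
\end{equation}

On the other hand, in $E$ we have $\omega\approx1$, and hence
\[
D(\nabla u,\nabla v)\approx G^{p-2}|\nabla w|^2\approx r^{-d+(\gamma_0-1)\beta}.
\]
Since $\max\{|w|,\Phi\}\lesssim r^{-\beta}$ and $\gamma_0<\gamma<1$, it follows that
\begin{equation}\label{eq:infinite}
\int_{B_\rho}D(\nabla u,\nabla v)\max\{|w|,\Phi\}^{\gamma-1}\gtrsim\int_{E\cap B_\rho}r^{-d-(\gamma-\gamma_0)\beta}=\infty .
\end{equation}

\emph{Step 5. Extension to $\Omega$.} When $p<2$ the map $\A$ is not Lipschitz at zero, so in this step and the next we avoid creating critical points. Fix $\rho$ such that $B_{4\rho}\subset\Omega$ and all the above estimates hold for $0<r\leq2\rho$. Let $u_\circ=\exp(-1/(3\rho-r))$ for $r<3\rho$, and $u_\circ=0$ otherwise. Then $\nabla u_\circ\neq0$ for $0<r<3\rho$, and $\A(\nabla u_\circ)$ is smooth in $\R^d\setminus\{0\}$.

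Take a smooth map $\tilde u$ on $\R^d\setminus\{0\}$ which equals $u$ for $r\leq\rho$ and $u_\circ$ for $r\geq2\rho$. The zeros of $\nabla\tilde u$ in $\{0<r<3\rho\}$ form a compact subset of the annulus $\{\rho<r<2\rho\}$. Let $\varphi$ be a smooth function, compactly supported in this annulus and equal to $1$ near those zeros. The range of the smooth map $\nabla\tilde u$ is a null set in $\R^{2\times d}$, because $2d>d$. Choose a matrix $\xi_0$ outside this range and redefine
\[
u(x)=\tilde u(x)-\varphi(x)\,\xi_0x .
\]
If $\xi_0$ is small enough, then $\nabla u\neq0$ for $0<r<3\rho$. Hence $\A(\nabla u)$ is smooth in $\R^d\setminus\{0\}$, and $u$ is unchanged in $B_\rho$.

Next put $v=u+(1-\chi(x/\rho'))w$. The gradient of the second term is $O(r^{-\beta-1})$, uniformly in $\rho'$, and it vanishes outside $B_{2\rho'}$. For small $\rho'$ it is at most $\frac12|\nabla u|$, so $\A(\nabla v)$ is also smooth in $\R^d\setminus\{0\}$. Define $R$ in $\R^d\setminus\{0\}$ by the second formula in \eqref{eq:R}. Then $\Div R=\Delta_pv-\Delta_pu$ by Lemma~\ref{lem:linear}(a). Nothing has changed in $B_{\rho'}$, and in $\Omega\setminus B_{\rho'}$ we take for $\Theta$ a constant so large that \eqref{eq:Theta} holds. Now (a), (b), and (c) follow from \eqref{eq:fbound}, the bound $|R|\lesssim r^{1-\lambda}$, \eqref{eq:finite}, and \eqref{eq:infinite}.

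\emph{Step 6. Removal of the singularity.} For $U\in\{u,v\}$ and large $n$ put
\[
U_n=\chi\Big(\frac x{r_n}\Big)U+r_n^{-\beta-1-\nu/2}\Big(1-\chi\Big(\frac x{2r_n}\Big)\Big)(x_1+ix_2).
\]
Then $U_n\in C_c^\infty(\Omega)$ and $U_n=U$ outside $B_{4r_n}$. For $x\in B_{2r_n}$, choose a unit vector $\mathbf e$ in the $(x_1,x_2)$-plane which is orthogonal to $x$. Since $\chi$ is radial and $\hat x\cdot\mathbf e=0$, the estimate \eqref{eq:mainpart} gives
\[
|\partial_{\mathbf e}U_n(x)|\geq r_n^{-\beta-1-\nu/2}-Cr_n^{-\beta-1-\nu/4}.
\]
For $2r_n\leq r\leq4r_n$, we get from $|\nabla U|\approx G$ and \eqref{eq:G} that
\[
|\nabla U_n|\geq c\,r_n^{-\beta-1-3\nu/4}-Cr_n^{-\beta-1-\nu/2}.
\]
Together with \eqref{eq:mainpart} and \eqref{eq:crude}, this shows that for large $n$ we have in $B_{4r_n}$
\[
r_n^{-\beta-1}\leq|\nabla U_n|,\qquad|\nabla U_n|+r_n|\nabla^2U_n|\lesssim r_n^{-\beta-1-3\nu}.
\]
So $\A(\nabla U_n)$ is smooth, and (d) follows in the same way as \eqref{eq:fbound}.
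\end{proof}

\subsection{Proof of the nonuniqueness theorem}

\begin{proof}[Proof of Theorem~\ref{thm:nonunique}]
We use the objects from Lemma~\ref{lem:pair}. Define $f=-\Delta_pu$ in $\Omega\setminus\{0\}$. This map is smooth away from the origin and compactly supported in $\Omega$. It belongs to $L^m(\Omega)$ because $\lambda m<d$. For large $n$ let
\[
R_n=\chi\Big(\frac x{4r_n}\Big)R,\qquad f_n=-\Delta_pu_n,\qquad g_n=-\Delta_pv_n+\Div R_n .
\]
By parts (a) and (d) of the lemma, $f_n$ and $g_n$ belong to $C_c^\infty(\Omega)$, agree with $f$ outside $B_{8r_n}$, and are $O(r_n^{-\lambda})$ in $B_{8r_n}$. Therefore
\[
\|f_n-f\|_{L^m}^m+\|g_n-f\|_{L^m}^m\lesssim r_n^{d-\lambda m}\to0 .
\]
Since $Sf_n=u_n\to u$ away from the origin, $u$ is an approximable solution to \eqref{pe}.

Let $y_n=Sg_n$. By Lemma~\ref{lem:compact}, along a subsequence $y_n\to y$ and $\nabla y_n\to\nabla y$ almost everywhere, where $y$ is an approximable solution with the same datum $f$. The definition of $g_n$ means that
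\[
\Div\big(\A(\nabla y_n)-\A(\nabla v_n)+R_n\big)=0.
\]
We apply Lemma~\ref{lem:stab} with $\Phi_n=\max\{r,4r_n\}^{-b}$ and $\Theta_n=\Theta\,\mathbf 1_{\{r>4r_n\}}$. Its hypotheses hold, because $R_n$ and $\nabla\Phi_n$ vanish in $B_{4r_n}$, while $v_n=v$ outside this ball. We obtain
\[
\int_\Omega D(\nabla y_n,\nabla v_n)\max\{|y_n-v_n|,\Phi_n\}^{\gamma-1}\lesssim\int_\Omega\Theta\,h_{|\nabla v|}(\Theta)\,\Phi^{\gamma-1}.
\]
By Lemma~\ref{lem:pair}(b) and the Fatou lemma,
\[
\int_\Omega D(\nabla y,\nabla v)\max\{|y-v|,\Phi\}^{\gamma-1}<\infty .
\]
By Lemma~\ref{lem:pair}(c), the same integral with $u$ in place of $y$ is infinite. Hence $y\neq u$.

It remains to produce a continuum of solutions. Let $\mathbf d(y_1,y_2)=\int_\Omega\min\{1,|y_1-y_2|\}$, and fix $0<c<\mathbf d(y,u)$. The function
\[
[0,1]\ni t\mapsto\mathbf d\big(S((1-t)f_n+tg_n),u\big)
\]
is continuous. Along our subsequence its values at $t=0$ and $t=1$ tend to $0$ and to $\mathbf d(y,u)$. So for large $n$ it takes the value $c$ at some $t_n$. The data $(1-t_n)f_n+t_ng_n$ have all the properties listed in the theorem. By Lemma~\ref{lem:compact}, a subsequence of the corresponding weak solutions converges to an approximable solution $y^c$ with $\mathbf d(y^c,u)=c$. Different values of $c$ give different solutions.
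\end{proof}

\section{Final discussion}\label{sec:final}

The two theorems also describe how the solutions depend on the data.

\begin{remark}[continuity and generic uniqueness]
Let $\Sigma(f)$ be the set of approximable solutions to \eqref{pe}, with the metric $\mathbf d$ of convergence in measure. Suppose that $f_n\to f$ in $L^1(\Omega)$ and $y_n\in\Sigma(f_n)$. Choose $\tilde f_n\in L^\infty(\Omega)$ with $\|\tilde f_n-f_n\|_{L^1}+\mathbf d(S\tilde f_n,y_n)<1/n$. Lemma~\ref{lem:compact} then shows that a subsequence of $(y_n)$ converges to an element of $\Sigma(f)$. This has two consequences for $N\geq2$ and $1\leq m<\infty$.

First, $S$ extends to a continuous map from $L^m(\Omega)$ to the space of measurable maps if and only if $m\geq m_*$. Second, for each $c>0$ the set of $f\in L^m(\Omega)$ with $\operatorname{diam}\Sigma(f)\geq c$ is closed, and by Theorem~\ref{thm:unique} it does not meet the dense subspace $L^\infty(\Omega)$. So even for $m<m_*$ the data with a unique approximable solution form a dense $G_\delta$ subset of $L^m(\Omega)$.
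\end{remark}

\subsection*{Open problems}
We close with two questions which our arguments do not answer.

\begin{problem}
The approximations in Theorem~\ref{thm:nonunique} are adapted to the datum. For a fixed mollifier $\varphi_\epsilon$, can $S(f*\varphi_\epsilon)$ fail to converge as $\epsilon\to0$ for some $f\in L^1(\Omega,\R^N)$?
\end{problem}

\begin{problem}
Lemma~\ref{lem:Kato} is pointwise, so it also applies to the parabolic system $\partial_tu=\Delta_pu$. For which $q$ does every initial datum in $L^q(\Omega,\R^N)$ determine a unique solution obtained by approximation?
\end{problem}

\begin{thebibliography}{99}

\bibitem{B6} P.~B\'enilan, L.~Boccardo, T.~Gallou\"et, R.~Gariepy, M.~Pierre, and J.~L. V\'azquez. An $L^1$-theory of existence and uniqueness of solutions of nonlinear elliptic equations. \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)}, 22:241--273, 1995.

\bibitem{BG1} L.~Boccardo and T.~Gallou\"et. Non-linear elliptic and parabolic equations involving measure data. \emph{J. Funct. Anal.}, 87:149--169, 1989.

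\bibitem{BG2} L.~Boccardo and T.~Gallou\"et. Nonlinear elliptic equations with right hand side measures. \emph{Comm. Partial Differential Equations}, 17:641--655, 1992.

\bibitem{BDS} M.~Bul\'{\i}\v{c}ek, L.~Diening, and S.~Schwarzacher. Existence, uniqueness and optimal regularity results for very weak solutions to nonlinear elliptic systems. \emph{Anal. PDE}, 9:1115--1151, 2016.

\bibitem{BS} M.~Bul\'{\i}\v{c}ek and S.~Schwarzacher. Existence of very weak solutions to elliptic systems of $p$-Laplacian type. \emph{Calc. Var. Partial Differential Equations}, 55:Art.~52, 2016.

\bibitem{CiM} A.~Cialdea and V.~Maz'ya. Criteria for the $L^p$-dissipativity of systems of second order differential equations. \emph{Ric. Mat.}, 55:233--265, 2006.

\bibitem{CM} A.~Cianchi and V.~Maz'ya. Optimal second-order regularity for the $p$-Laplace system. \emph{J. Math. Pures Appl. (9)}, 132:41--78, 2019.

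\bibitem{CT} M.~Colombo and R.~Tione. Non-classical solutions of the $p$-Laplace equation. \emph{J. Eur. Math. Soc.}, 27, 2025.

\bibitem{DM} G.~Dal Maso and F.~Murat. Almost everywhere convergence of gradients of solutions to nonlinear elliptic systems. \emph{Nonlinear Anal.}, 31:405--412, 1998.

\bibitem{Da} A.~Dall'Aglio. Approximated solutions of equations with $L^1$ data. Application to the $H$-convergence of quasi-linear parabolic equations. \emph{Ann. Mat. Pura Appl. (4)}, 170:207--240, 1996.

\bibitem{DKM} C.~De Filippis, T.~Kuusi, and G.~Mingione. Nonlinear Calder\'on--Zygmund theorems. Preprint, arXiv:2612.00590, 2026.

\bibitem{DG} E.~De Giorgi. Un esempio di estremali discontinue per un problema variazionale di tipo ellittico. \emph{Boll. Un. Mat. Ital. (4)}, 1:135--137, 1968.

\bibitem{DE} L.~Diening and F.~Ettwein. Fractional estimates for non-differentiable elliptic systems with general growth. \emph{Forum Math.}, 20:523--556, 2008.

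\bibitem{DHM1} G.~Dolzmann, N.~Hungerb\"uhler, and S.~M\"uller. Non-linear elliptic systems with measure-valued right hand side. \emph{Math. Z.}, 226:545--574, 1997.

\bibitem{DHM2} G.~Dolzmann, N.~Hungerb\"uhler, and S.~M\"uller. Uniqueness and maximal regularity for nonlinear elliptic systems of $n$-Laplace type with measure valued right hand side. \emph{J. Reine Angew. Math.}, 520:1--35, 2000.

\bibitem{FR} M.~Fuchs and J.~Reuling. Non-linear elliptic systems involving measure data. \emph{Rend. Mat. Appl. (7)}, 15:311--319, 1995.

\bibitem{GIS} L.~Greco, T.~Iwaniec, and C.~Sbordone. Inverting the $p$-harmonic operator. \emph{Manuscripta Math.}, 92:249--258, 1997.

\bibitem{IS} T.~Iwaniec and C.~Sbordone. Weak minima of variational integrals. \emph{J. Reine Angew. Math.}, 454:143--161, 1994.

\bibitem{KPR} A.~Ka{\l}amajska, D.~Pe\v{s}a, and A.~Rutkowski. Singular semilinear elliptic equations in nondivergence form. Preprint, arXiv:2605.03704, 2026.

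\bibitem{KM} T.~Kuusi and G.~Mingione. Vectorial nonlinear potential theory. \emph{J. Eur. Math. Soc.}, 20:929--1004, 2018.

\bibitem{Na} J.~Nash. $C^1$ isometric imbeddings. \emph{Ann. of Math. (2)}, 60:383--396, 1954.

\bibitem{Se} J.~Serrin. Pathological solutions of elliptic differential equations. \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci. (3)}, 18:385--387, 1964.

\end{thebibliography}

\end{document}
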